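\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Eigenvalues of the $GL_3$ spectral large sieve]{The eigenvalues of the $GL_3$ spectral large sieve, and bilinear forms with Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the order of magnitude of the $k$-th eigenvalue of the spectral large sieve for cusp forms on $SL_3(\mz)$, for all $k$ up to a constant multiple of the rank. We also improve the known bounds for bilinear forms with $GL_3$ Kloosterman sums.
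\end{abstract}
\maketitle

\section{Introduction}
A family $\cF$ of automorphic forms gives rise to the Hermitian form
\[
\sum_{f\in\cF}\Big|\sum_{n\le N}a_n\lambda_f(n)\Big|^2,
\]
and a large sieve inequality is a bound for its largest eigenvalue. If the $\lambda_f(n)$ behaved like independent random numbers, every eigenvalue would be $O(|\cF|+N)$. When this fails, the largest eigenvalue tells only part of the story: one would like to know in how many directions it fails, and by how much. For the classical large sieve, the whole spectrum was studied by Boca and Radziwi\l\l{} \cite{BR}. Here we answer this question for the $GL_3$ family considered by Young \cite{Y1}.

Let $\phi_j$ run over the Hecke--Maass cusp forms for $SL_3(\mz)$, with Hecke eigenvalues $\lambda_j(m,n)$ and spectral parameters $\nu_1,\nu_2$, normalized as in \cite{Bl2,Y1}. Put $R_j=\operatorname{Res}_{s=1}L(s,\phi_j\times\overline{\phi_j})$. For $T_1,T_2\ge1$, let $\cF$ consist of the $\phi_j$ whose spectral parameters can be chosen with
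\[
|\nu_1-iT_1|\le\Delta,\qquad|\nu_2-iT_2|\le\Delta .
\]
Here $\Delta$ is fixed and larger than a certain absolute constant, and implied constants may depend on it. We write
\[
T=T_1+T_2,\qquad V=T_1T_2(T_1+T_2),
\]
so that $V$ is the size of the family. Let $\Lambda_1(N)\ge\Lambda_2(N)\ge\cdots$ be the eigenvalues, followed by zeros, of
\begin{equation}\label{eq:form}
\sum_{\phi_j\in\cF}\frac1{R_j}\Big|\sum_{n\le N}a_n\lambda_j(n,1)\Big|^2 .
\end{equation}

\begin{mytheo}\label{thm:main}
There are constants $c,C>0$ such that, for all $T_1,T_2,N\ge1$ and all $1\le k\le1+c\min(V,N)$,
\begin{equation}\label{eq:main}
\Lambda_k(N)\asymp V+N+\min\Big(TN,\ \frac{(VN)^{2/3}}{k^{1/3}}\Big).
\end{equation}
The upper bound holds for every $k$, and $\Lambda_k(N)=0$ for $k>C\min(V,N)$. All this remains true if the inner sum in \eqref{eq:form} is replaced by $\sum_{m^2n\le N}a_{m,n}\lambda_j(m,n)$.
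\end{mytheo}

There is no $\varepsilon$ in either direction, and the family may meet the walls of the Weyl chamber.

Earlier work concerns $k=1$. Improving on Blomer \cite{Bl2}, Young \cite[Theorem 1.1]{Y1} proved $\Lambda_1(N)\ll(V+T_1T_2N^{3/2})^{1+\varepsilon}$. For $T_1\asymp T_2$ this was superseded by
\begin{equation}\label{eq:old}
\Lambda_1(N)\ll\min\big(T^3+T^2N,\ T^5+N+T^2N^{2/3}\big)^{1+\varepsilon}.
\end{equation}
The first bound is due to Blomer and Buttcane \cite{BB} (see \cite[Theorem 1.1]{Y2}), and the second to Young \cite{Y2}. In this situation, \eqref{eq:main} with $k=1$ reads $\Lambda_1(N)\asymp T^3+N+\min(TN,T^2N^{2/3})$. This saves a power of $T$ over \eqref{eq:old} for $T^{1+\varepsilon}\le N\le T^{9/2-\varepsilon}$. The lower bounds in \cite{BB,Y2} come from Eisenstein series, whereas \eqref{eq:main} involves cusp forms alone. Young \cite{Y2} noticed that the term $(VN)^{2/3}$ has a counterpart in Heath-Brown's cubic large sieve, where it is now known to be necessary \cite{DR,FDH}.

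Knowledge of the other eigenvalues shows that the ideal bound $V+N$, although false, survives in several forms. First, we can say how many linear conditions are needed to restore it.

\begin{mycoro}\label{coro:codim}
Fix a sufficiently large $A$. Let $d$ be the least codimension of a space of sequences on which \eqref{eq:form} is at most $A(V+N)\sum|a_n|^2$. Then
\[
d\ll\min(N^2/V,\ V^2/N).
\]
There is $B=B(A)$ such that this is the exact order of $d$ for $BT_1T_2\le N\le V^2/B$.
\end{mycoro}

Second, the large eigenvalues do not affect the moments of the spectrum of order less than three.

\begin{mycoro}\label{coro:moments}
For fixed $0<p<3$ we have $\sum_k\Lambda_k(N)^p\asymp VN(V+N)^{p-1}$. In particular,
\[
\sum_{m,n\le N}\Big|\sum_{\phi_j\in\cF}\frac{\lambda_j(m,1)\overline{\lambda_j(n,1)}}{R_j}\Big|^2\asymp VN(V+N).
\]
\end{mycoro}

Thus the orthogonality relation for $\cF$ has square-root cancellation on average over $m,n\le V$. The range $p<3$ is best possible, as \eqref{eq:main} with $N=V$ shows.

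Third, the proof gives the estimate for cubes that the ideal large sieve would imply. We write $\|a\|^2=\sum|a_n|^2$.

\begin{mycoro}\label{coro:cubes}
For any complex numbers $a_n$,
\[
\sum_{\phi_j\in\cF}\frac1{R_j}\Big|\sum_{n\le N}a_n\lambda_j(n,1)\Big|^3\ll(VN)^{\varepsilon}N^{1/2}(V+N)\|a\|^3 .
\]
\end{mycoro}

In \cite{Y1,BB} the large sieve is deduced from a bound for bilinear forms with the long element Kloosterman sum \cite{BFG},
\[
S(1,m,n,1;D_1,D_2)=\sum e\Big(\frac{B_1+n(Y_1D_2-Z_1B_2)}{D_1}+\frac{mB_2+Y_2D_1-Z_2B_1}{D_2}\Big).
\]
The sum is over $B_i,C_i\bmod D_i$ with $(B_i,C_i,D_i)=1$ and $D_1C_2+B_1B_2+C_1D_2\equiv0\pmod{D_1D_2}$, and $Y_iB_i+Z_iC_i\equiv1\pmod{D_i}$. It does not depend on the choices made. Our proof of Theorem \ref{thm:main} avoids these sums, but a similar count of primitive lattice points also improves the bilinear estimate. Put
\[
\mathcal S=\sum_{D_1\le X_1}\sum_{D_2\le X_2}\gamma_{D_1,D_2}\sum_{m,n\le N}\alpha_m\beta_nS(1,m,n,1;D_1,D_2),\qquad|\gamma_{D_1,D_2}|\le1 .
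\]

\begin{mytheo}\label{thm:Kl}
Let $X=\max(X_1,X_2)$ and $Y=\min(X_1,X_2)\ge1$. Then
\begin{equation}\label{eq:Kl}
|\mathcal S|\ll\big(X^2Y+X^2N^{1/2}+(XY^{1/2}+X^{1/2}Y^{3/2})N\big)\|\alpha\|\,\|\beta\| .
\end{equation}
If $Y\ge2$ and $N\ge X$, there are nonzero $\alpha,\beta,\gamma$ with
\[
|\mathcal S|\gg(\log Y)^{-1}(XY^{1/2}+X^{1/2}Y^{3/2})N\|\alpha\|\,\|\beta\|.
\]
\end{mytheo}

In place of the factor in \eqref{eq:Kl}, Young \cite[Corollary 1.3]{Y1} has $(XY)^{1+\varepsilon}(X^2+N)^{1/2}(Y^2+N)^{1/2}$. Blomer and Buttcane \cite[Theorem 1]{BB} have
\[
X^\varepsilon\big(X^2Y+X^2Y^{1/2}N^{1/2}+XYN\big).
\]
So we remove the $\varepsilon$, save $Y^{1/2}$ in the second term, and save $\min(Y,X/Y)^{1/2}$ in the third. The bound \eqref{eq:Kl} is sharp up to a logarithm whenever its last term dominates, for instance for $N\ge X^2/Y$. We do not determine the true order for small $N$ and very unbalanced moduli.

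Bounding a large sieve by duality and Rankin--Selberg theory goes back to Duke and Kowalski \cite{DK}, and geometric arguments were used in the conductor aspect by Venkatesh \cite{Ve}. From Blomer \cite{Bl1} we borrow the idea of combining Stade's formula in a bounded spectral ball with a pointwise bound for a degenerate Eisenstein series. The starting point for Theorem \ref{thm:Kl} is a formula of K\i ral and Nakasuji \cite{KN}.

\section{Heuristic remarks}
This informal section is not used in the proofs.

\subsection{The upper bound}
View $SL_3(\mz)\backslash\mathcal H$ as a space of lattices, and let $\phi=\sum b_j\phi_j$. The dual of \eqref{eq:form} is essentially at most $V\int|\phi|^2E$, where $E$ counts primitive vectors of length at most $(N/V)^{1/3}$. Usually $E\ll1+N/V$, which would give the ideal bound. However, if the dual lattice has a short vector, of length $\rho$, then one plane may contain $(N/V)^{2/3}/\rho$ of these vectors. The region $\rho\le r$ has volume about $r^3$, so it has room for about $Vr^3$ dimensions of the span of $\cF$. Taking $k=Vr^3$ produces $(VN)^{2/3}k^{-1/3}$.

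\subsection{The lower bound}
Suppose that a character $\chi(n)n^{-it}$ twists the forms in $\cF$ to conductor $NK$. The functional equation then turns a sum of length $N$ into one of length $K$. There are about $\cN=\min(KTN/V,(NK)^{2/3}V^{-1/3})$ such characters. If $K<\cN<N$, then $\cN$ almost orthogonal sequences are mapped into a space of dimension about $K$. This should force about $K$ eigenvalues of size $V\cN/K$, which is the last term of \eqref{eq:main}.

\section{Preliminary results}
\subsection{Hecke eigenvalues}
Write $\lambda_j(n)=\lambda_j(1,n)$. Since $\lambda_j(m,n)=\overline{\lambda_j(n,m)}$, we may use $\lambda_j(n)$ in \eqref{eq:form} without changing the eigenvalues. The Hecke relations \cite[Theorem 6.4.11]{Go} give
\begin{equation}\label{eq:Hecke}
|\lambda_j(n)|^2=\sum_{d|n}\lambda_j(d,d),\qquad\lambda_j(m,n)=\sum_{d|(m,n)}\mu(d)\overline{\lambda_j(m/d)}\lambda_j(n/d).
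\end{equation}
By \cite{LRS}, we have $\lambda_j(n)\ll n^{2/5+\varepsilon}$, and the Langlands parameters have real parts at most $2/5$ in absolute value. By unitarity, they are either purely imaginary or of the shape $\{\theta+it,-\theta+it,-2it\}$. We also recall \cite[\S7.4]{Go} that
\begin{equation}\label{eq:RS}
\sum_{m,n\ge1}\frac{|\lambda_j(m,n)|^2}{(m^2n)^s}=\frac{L(s,\phi_j\times\overline{\phi_j})}{\zeta(3s)}\qquad(\Re s>1).
\end{equation}

\begin{mylemma}[{\cite[Theorem 1]{Bl2}}]\label{lemma:Weyl}
There is an absolute $\Delta_1$ such that $\sum_{\phi_j\in\cF}R_j^{-1}\asymp V$ when $\Delta=\Delta_1$ and $T_1,T_2$ are sufficiently large.
\end{mylemma}

\subsection{Whittaker functions}
Let $\Gamma=SL_3(\mz)$. On the symmetric space $\mathcal H$ we use the notation
\[
z=\begin{pmatrix}1&x_2&x_3\\&1&x_1\\&&1\end{pmatrix}\begin{pmatrix}y_1y_2&&\\&y_1&\\&&1\end{pmatrix},\qquad\delta=y_1^2y_2,\qquad d^*y=\frac{dy_1dy_2}{(y_1y_2)^3},\qquad dz=dx\,d^*y .
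\]
For a cusp form $\phi$ put $\widehat\phi(m,n;y)=\int_{[0,1]^3}\phi(z)e(-mx_1-nx_2)\,dx$. This vanishes if $mn=0$.

Let $W_j(y)$ be the Whittaker function of $\phi_j$, and let $W_0(y)$ be the one with spectral parameters $(iT_1,iT_2)$. We scale all of them so that $\int|W|^2\delta\,d^*y=1$, and we take the $\phi_j$ orthonormal. With a suitable choice of phases, the Rankin--Selberg method (cf.\ \cite[Lemma 1]{Bl2}) gives
\begin{equation}\label{eq:Fourier}
\widehat{\phi_j}(m,\pm n;y)=\kappa\,\frac{\lambda_j(m,n)}{R_j^{1/2}\,mn}\,W_j(my_1,ny_2)\qquad(m,n\ge1),
\end{equation}
where $\kappa>0$ is absolute.

\begin{mylemma}\label{lemma:W}
Fix $s\ge9/10$. If $W,W'$ are among $W_0$ and the $W_j$ with $\phi_j\in\cF$, then
\[
\Big|\int W\overline{W'}\,\delta^s\,d^*y\Big|\asymp V^{s-1}.
\]
Moreover $\int|W_0|^2(y_1^2+y_2^2)\delta^s\,d^*y\ll T^2V^{s-1}$.
\end{mylemma}
\begin{proof}
The integrals converge by \cite[Proposition 1]{Bl2}, since $s>4/5$. Let $\alpha$, $\alpha'$ and $i\tau$ be the Langlands parameters of $W$, $W'$ and $W_0$. Stade's formula (\cite{St}, \cite[Proposition 2]{Bl2}) states that, for the completed Whittaker functions, the first integral is an absolute constant times
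\[
\frac{\pi^{-3s}}{\Gamma(3s/2)}\prod_{a,b=1}^3\Gamma\Big(\frac{s+\alpha_a+\overline{\alpha'_b}}2\Big).
\]
By Stirling's formula its modulus is
\[
\asymp\prod_{a,b}(1+|\tau_a-\tau_b|)^{(s-1+\Re\alpha_a+\Re\alpha'_b)/2}e^{-\pi|\tau_a-\tau_b|/4}.
\]
Nonzero real parts come in pairs $\pm\theta$, at two indices whose $\tau_a$ differ by $O(1)$, so they may be dropped. What remains is $\asymp V^{s-1}$ times a factor independent of $s,W,W'$. Our normalization removes this factor.

Next let $\partial_a=y_a\,\partial/\partial y_a$ and $\mathcal L=\partial_1^2-\partial_1\partial_2+\partial_2^2$. In terms of $\psi=W_0/(y_1y_2)$, the Laplace equation for $W_0(y)e(x_1+x_2)$ (see \cite[\S6.1]{Go}) is
\[
\mathcal L\psi=\big(4\pi^2(y_1^2+y_2^2)-3(T_1^2+T_1T_2+T_2^2)\big)\psi .
\]
The quadratic form defining $\mathcal L$ is positive, so
\[
\mathcal L|\psi|^2\ge2\Re(\overline\psi\mathcal L\psi)\ge\big(8\pi^2(y_1^2+y_2^2)-6T^2\big)|\psi|^2.
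\]
Multiply by $\delta^s\eta(B^{-1}\log y_1,B^{-1}\log y_2)$, where $\eta\ge0$ is a smooth cutoff equal to $1$ near the origin, and integrate against $dy_1dy_2/(y_1y_2)$. After integration by parts, the left side is $O(\int|W_0|^2\delta^sd^*y)$, uniformly in $B\ge1$. Now let $B\to\infty$.
\end{proof}

\subsection{Lattices}
Let $L_z\subset\mr^3$ be the lattice spanned by the rows of $z$, scaled to covolume one. Let $\rho(z)$ be the length of a shortest nonzero vector of the dual lattice $L_z^*$. By Minkowski's theorem, $\rho(z)\le2$.

Let $\Gamma_\infty\subset P\subset\Gamma$ be the upper triangular unipotent subgroup and the subgroup with last row $(0,0,1)$. Given $\gamma\in\Gamma$, scale $\gamma z$ to determinant one. Let $v$ be its last row, and $w$ the cross product of its last two rows. This identifies $P\backslash\Gamma$ with the primitive $v\in L_z$, and $\Gamma_\infty\backslash\Gamma$ with the orthogonal pairs of primitive vectors $v\in L_z$, $w\in L_z^*$. The coordinates $y=y(\gamma z)$ satisfy
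\begin{equation}\label{eq:vw}
|v|^3=\frac1\delta,\qquad|v||w|=\frac1{y_1y_2},\qquad\frac{|v|^2}{|w|}=\frac1{y_1}.
\end{equation}
For $\Omega\subset(0,\infty)^2$, let $E_\Omega(z)$ be the number of cosets in $P\backslash\Gamma$ containing at least one $\gamma$ with $y(\gamma z)\in\Omega$. It is important that each $v$ is counted once, however many $w$ go with it.

\begin{mylemma}\label{lemma:unfold}
For a finite linear combination $\phi$ of the $\phi_j$,
\[
2\sum_{m,n\ge1}\int_\Omega|\widehat\phi(m,n;y)|^2d^*y\le\int_{\Gamma\backslash\mathcal H}|\phi|^2E_\Omega\,dz .
\]
Equality holds if $\Omega$ is defined by a condition on $\delta$ alone.
\end{mylemma}
\begin{proof}
Let $\mathcal Z$ be the set of $z$ such that $y(pz)\in\Omega$ for some $p\in P$. The right side unfolds to $\int_{P\backslash\mathcal Z}|\phi|^2$. The set $\mathcal Z$ is invariant under the matrices $n(u)=\left(\begin{smallmatrix}I_2&u\\0&1\end{smallmatrix}\right)$, $u\in\mr^2$.

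For a row vector $\xi\in\mz^2$ put $\phi^\xi(z)=\int_{[0,1]^2}\phi(n(u)z)e(-\xi u)\,du$. Then $\phi^0=0$, and $\phi^\xi(pz)=\phi^{\xi g}(z)$, where $g$ is the upper left block of $p\in P$. Every $\xi\ne0$ equals $(0,m)g$ for a unique $m\ge1$ and $p\in\Gamma_\infty\backslash P$. By Parseval's identity and unfolding,
\[
\int_{P\backslash\mathcal Z}|\phi|^2=\int_{P\backslash\mathcal Z}\sum_\xi|\phi^\xi|^2=\sum_{m\ge1}\int_{\Gamma_\infty\backslash\mathcal Z}|\phi^{(0,m)}|^2 .
\]
Now $\mathcal Z\supseteq\{z:y\in\Omega\}$, with equality in the stated case because $\delta$ is $P$-invariant. Parseval's identity in $x_2$ and \eqref{eq:Fourier} finish the proof.
\end{proof}

We shall use the following standard fact. If a symmetric convex body in $\mr^d$ contains $d$ independent vectors of a lattice, then the number of lattice points in it is $O_d(\text{volume}/\text{covolume})$.

\begin{mylemma}\label{lemma:count}
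Let $\Omega$ be defined by $\delta^{-1}\le H^3$, $(y_1y_2)^{-1}\le Z$ and $y_1^{-1}\le Z$. Then
\[
E_\Omega(z)\ll1+H^3+\min\big(Z,\ H^2/\rho(z)\big).
\]
\end{mylemma}
\begin{proof}
By \eqref{eq:vw}, we are counting primitive $v$ with $|v|\le H$ for which some primitive $w\perp v$ has $|v||w|\le Z$ and $|v|^2\le Z|w|$. If these $v$ span a line there are at most two, and if they span $\mr^3$ there are $O(H^3)$.

Otherwise they span a plane $w_0^\perp$, with $w_0\in L_z^*$ primitive. The lattice $L_z\cap w_0^\perp$ has covolume $|w_0|\ge\rho(z)$, which gives the bound $O(H^2/\rho(z))$.

To obtain $O(Z)$ it suffices to show that $|v|^2\le Z|w_0|$ for each $v$. This is given if $w=\pm w_0$. If not, then $w\times w_0$ is a nonzero vector of $L_z$ parallel to $v$. Hence $|v|\le|w||w_0|$, and $|v|^2\le|v||w||w_0|\le Z|w_0|$.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{thm:main}}
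Let $\cG\subseteq\cF$ be nonempty. Let $\Lambda_k^*(\cG,N)$ be the eigenvalues of the form
\[
\mathcal Q(b)=\sum_{m^2n\le N}\Big|\sum_{\phi_j\in\cG}b_jR_j^{-1/2}\lambda_j(m,n)\Big|^2,
\]
and denote its trace by
\[
t_{\cG}(N)=\sum_{\phi_j\in\cG}\frac1{R_j}\sum_{m^2n\le N}|\lambda_j(m,n)|^2.
\]
By duality, the $\Lambda_k^*(\cF,N)$ are the eigenvalues in the last sentence of Theorem \ref{thm:main}, and $\Lambda_k(N)\le\Lambda^*_k(\cF,N)$. It is therefore enough to bound $\Lambda_k^*$ from above and $\Lambda_k$ from below.

\subsection{A majorant}
Put $\ell_j=V\int W_j\overline{W_0}(\delta/V)^2d^*y$. By Lemma \ref{lemma:W}, $|\ell_j|\asymp1$.

\begin{myprop}\label{prop:major}
With $\phi=\sum_{\phi_j\in\cG}b_j\ell_j^{-1}\phi_j$, we have
\[
\mathcal Q(b)\ll\int_{\Gamma\backslash\mathcal H}|\phi(z)|^2\Big(V+N+\min\Big(TN,\frac{V^{1/3}N^{2/3}}{\rho(z)}\Big)\Big)dz .
\]
\end{myprop}
\begin{proof}
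Let $\Phi_{m,n}=\sum_jb_j\ell_j^{-1}R_j^{-1/2}\lambda_j(m,n)W_j$. The inner sum in $\mathcal Q(b)$ equals $V\int\Phi_{m,n}\overline{W_0}(\delta/V)^2d^*y$. Define
\[
J(y)=1+\frac V\delta\Big(1+\frac{y_1+y_2}T\Big).
\]
Lemma \ref{lemma:W}, with $s=2$ and $s=4$, gives $\int|W_0|^2(\delta/V)^4J^2d^*y\ll V^{-1}$. By Cauchy's inequality and \eqref{eq:Fourier},
\[
\mathcal Q(b)\ll V\sum_{m^2n\le N}\int\frac{|\Phi_{m,n}(y)|^2}{J(y)^2}d^*y\ll V\sum_{m^2n\le N}\int\frac{|\widehat\phi(m,n;y)|^2}{J(my_1,ny_2)^2}d^*y .
\]
If $m^2n\le N$ and $J(my_1,ny_2)\le A$, then
\[
\frac1\delta\le\frac{Am^2n}V\le\frac{AN}V,\qquad\frac1{y_1y_2}\le\frac{ATmn}V\le\frac{ATN}V,\qquad\frac1{y_1^2}\le\frac{ATm^2}V\le\frac{ATN}V .
\]
So $y$ lies in the set $\Omega_A$ of Lemma \ref{lemma:count} with $H^3=AN/V$ and $Z=A(1+TN/V)$. This set does not depend on $m,n$. Lemma \ref{lemma:unfold} now gives
\[
\mathcal Q(b)\ll V\sum_{A=1,2,4,\dots}A^{-2}\int_{\Gamma\backslash\mathcal H}|\phi|^2E_{\Omega_A}\,dz.
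\]
The bound for $E_{\Omega_A}$ in Lemma \ref{lemma:count} grows at most linearly in $A$, and the result follows.
\end{proof}

\subsection{Mass in the cusp}
Define
\[
M(\cG)=\sup_{X\ge1}\frac{V\,t_\cG(X)}{X(V+X)} .
\]
This is finite, because $\cG$ is finite and \eqref{eq:RS} converges at $s=2$.

\begin{mylemma}\label{lemma:mass}
For all $r>0$ we have $\sum_{\phi_j\in\cG}\int_{\rho(z)\le r}|\phi_j|^2dz\ll M(\cG)r^3$.
\end{mylemma}
\begin{proof}
We may assume $r\le2$. The dual form $\widetilde\phi_j(z)=\phi_j({}^tz^{-1})$ has eigenvalues $\overline{\lambda_j(m,n)}$ and spectral parameters $(\nu_2,\nu_1)$. Lemma \ref{lemma:W}, with $T_1$ and $T_2$ interchanged, applies to its Whittaker function $\widetilde W_j$. Take $\Omega=\{\delta\ge r^{-3}\}$. By \eqref{eq:vw} and the case of equality in Lemma \ref{lemma:unfold},
\[
\int_{\rho(z)\le r}|\phi_j|^2\le\int_{\Gamma\backslash\mathcal H}|\widetilde\phi_j|^2E_\Omega=\frac{2\kappa^2}{R_j}\sum_{m,n}|\lambda_j(m,n)|^2\int_{\delta\ge m^2n/r^3}|\widetilde W_j|^2d^*y .
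\]
Put $X_0=r^3V\le8V$. Inserting the factor $(r^3\delta/m^2n)^s\ge1$ shows that the last integral is $O(V^{-1}(X_0/m^2n)^s)$, both for $s=9/10$ and for $s=3$. The sum over $\cG$ is therefore
\[
\ll\frac{M(\cG)}{V^2}\sum_{X=1,2,4,\dots}X(V+X)\min\Big(\Big(\frac{X_0}X\Big)^{9/10},\Big(\frac{X_0}X\Big)^3\Big)\ll\frac{M(\cG)X_0(V+X_0)}{V^2}\ll M(\cG)r^3.\qedhere
\]
\end{proof}

\begin{myprop}\label{prop:upper}
For all $k\ge1$,
\[
\Lambda_k^*(\cG,N)\ll V+N+\min\Big(TN,\Big(\frac{VN^2M(\cG)}k\Big)^{1/3}\Big).
\]
\end{myprop}
\begin{proof}
Since $\int|\phi|^2\ll\|b\|^2$, Proposition \ref{prop:major} gives the bound $V+TN$. For any $r>0$ it also gives
\[
\mathcal Q(b)\ll\Big(V+N+\frac{V^{1/3}N^{2/3}}r\Big)\|b\|^2+V^{1/3}N^{2/3}\int_{\rho(z)\le r}\frac{|\phi|^2}{\rho}\,dz .
\]
The last integral is a nonnegative Hermitian form in $b$. By Lemma \ref{lemma:mass}, applied to $r,r/2,r/4,\dots$, its trace is $O(M(\cG)r^2)$. So it is $O(M(\cG)r^2k^{-1}\|b\|^2)$ on a subspace of codimension less than $k$. Choose $r^3=k/M(\cG)$ and use the min-max principle.
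\end{proof}

\subsection{Completion of the upper bound}
Proposition \ref{prop:upper} can be used to bound $M=M(\cF)$ itself. There are at most $2X$ pairs with $m^2n\le X$, so
\[
t_\cF(X)=\sum_{k\le2X}\Lambda_k^*(\cF,X)\ll X(V+X)+(VM)^{1/3}X^{4/3}\ll\big(1+(M/V)^{1/3}\big)X(V+X).
\]
Thus $M/V\ll1+(M/V)^{1/3}$, and as $M$ is finite, $M\ll V$. This proves the upper bound in \eqref{eq:main} for all $k$.

Lemma \ref{lemma:mass} with $r=2$ now gives $|\cF|\ll V$, so the rank is $O(\min(V,N))$, as asserted. Summing the upper bound over $k\ll\min(V,N)$, we also obtain
\begin{equation}\label{eq:traceupper}
t_\cF(N)\ll VN .
\end{equation}

\section{Proof of the lower bound in Theorem \ref{thm:main}}
Passing to a subfamily can only decrease the eigenvalues. If $\Delta\ge\Delta_1+T_0$, then $\cF$ contains the family of radius $\Delta_1$ attached to $(T_1+T_0,T_2+T_0)$. For fixed $T_0$, this shift changes $V$ and $T$ by bounded factors. In this section we may therefore assume that $\Delta=\Delta_1$ and that $T_1,T_2$ exceed a large absolute constant. Then Lemma \ref{lemma:Weyl} applies, and all the Langlands parameters in $\cF$ are purely imaginary.

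\subsection{The trace}
Put
\[
\Sigma(K)=\sum_{\phi_j\in\cF}\frac1{R_j}\sum_{n\le K}|\lambda_j(n)|^2=\sum_k\Lambda_k(K).
\]

\begin{mylemma}\label{lemma:trace}
For all $K\ge1$ we have $\Sigma(K)\asymp VK$.
\end{mylemma}
\begin{proof}
The upper bound follows from \eqref{eq:traceupper}. Give $\cF$ the probability measure proportional to $R_j^{-1}$, and put $Y=V^{1/6}$. Since $\Lambda_1^*(\cF,Y^3)\ll V$, we have
\begin{equation}\label{eq:adjoint}
\mathbb E\Big|\sum_{d\le Y}c_d\lambda_j(d,d)\Big|^2\ll\sum_d|c_d|^2
\end{equation}
for any $c_d$. We treat three ranges of $K$.

\emph{Small $K$.} Let $P_0$ be a large constant, and let $\mathcal R$ be the set of positive integers with no prime factor $\le P_0$. Its counting function is $c_0u+O_{P_0}(\min(1,u))$ for $u>0$, where $c_0=c_0(P_0)>0$. By \eqref{eq:Hecke}, for $1\le x\le Y$,
\[
\sum_{n\le x,\ n\in\mathcal R}|\lambda_j(n)|^2=c_0x(1+\Theta_j)+\mathcal E_j(x),\qquad\Theta_j=\sum_{1<d\le Y,\ d\in\mathcal R}\frac{\lambda_j(d,d)}d .
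\]
Here $\mathcal E_j(x)$ is a sum as in \eqref{eq:adjoint}, with $c_d\ll_{P_0}\min(1,x/d)$. Hence $\mathbb E|\Theta_j|^2\ll1/P_0$ and $\mathbb E|\mathcal E_j(x)|^2\ll_{P_0}x$.

Fix $P_0$, and then $x_0$, sufficiently large. By Chebyshev's inequality, with probability at least $3/4$ we have $|\Theta_j|\le1/4$ and $|\mathcal E_j(x)|\le c_0x/4$ for every power of two $x\in[x_0,Y]$. As $\lambda_j(1)=1$, these $\phi_j$ satisfy
\begin{equation}\label{eq:small}
\sum_{n\le x}|\lambda_j(n)|^2\gg x\qquad\text{for all }1\le x\le Y.
\end{equation}
This proves the lemma for $K\le Y$.

\emph{Intermediate $K$.} Let $Y<K\le V^A$, where $A$ is an absolute positive integer specified below. Put $r=12A$ and $H=K^{1/(r+1)}$, so that $H$ is large and $H^2\le Y$. For $1\le i\le r$ let $I_i=(H^{1+(i-1)/r^2},H^{1+i/r^2}]$. Summing over primes,
\[
\sum_{p\in I_i}\frac{|\lambda_j(p)|^2}p=\sum_{p\in I_i}\frac1p+\sum_{p\in I_i}\frac{\lambda_j(p,p)}p .
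\]
The first sum on the right is $\gg1$. The second has mean square $O(1/H)$, by \eqref{eq:adjoint}. So with probability at least $1/2$, the left side is $\gg1$ for every $i$, and \eqref{eq:small} holds.

Consider $n=n_0p_1\cdots p_r\le K$ with $p_i\in I_i$. Since $1\le K/(p_1\cdots p_r)<H$, the factors are pairwise coprime and are determined by $n$. For the forms just selected, multiplicativity gives
\[
\sum_{n\le K}|\lambda_j(n)|^2\gg K\prod_{i=1}^r\sum_{p\in I_i}\frac{|\lambda_j(p)|^2}p\gg K .
\]

\emph{Large $K$.} Fix a smooth $f$ on $[0,\infty)$ with $1_{[0,1/2]}\le f\le1_{[0,1]}$. Use Mellin inversion in \eqref{eq:RS} and move to $\Re s=1/2$. The convexity bound gives
\[
\sum_{\phi_j\in\cF}\frac1{R_j}\sum_{m,n}|\lambda_j(m,n)|^2f\Big(\frac{m^2n}K\Big)=c_f|\cF|K+O(V^BK^{1/2}),
\]
with $c_f>0$ and an absolute positive integer $B$. Take $A=2B$, so that the error is $O(K)$ for $K\ge V^A$. At $K=V^A$ the left side is at least $\Sigma(K/2)\gg VK$, whence $|\cF|\gg V$. It follows that $t_\cF(K)\gg VK$ for all $K\ge V^A$.

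On the other hand, \eqref{eq:Hecke}, the bound $\lambda_j(m)\ll m^{2/5+\varepsilon}$ and \eqref{eq:traceupper} give
\[
t_\cF(K)\ll\sum_mm^{9/10}\Sigma(K/m^2)\ll m_0^2\,\Sigma(K)+m_0^{-1/10}VK
\]
for any $m_0\ge1$. Taking $m_0$ to be a large constant finishes the proof.
\end{proof}

Suppose that $k-1\le c\min(V,N)$, with $c<1$. The upper bound gives
\[
\sum_{i<k}\Lambda_i(N)\ll(k-1)(V+N)+(VN(k-1))^{2/3}\ll c^{2/3}VN.
\]
For small $c$ the remaining eigenvalues sum to $\gg VN$, by Lemma \ref{lemma:trace}. Only $O(\min(V,N))$ of them are nonzero, so
\begin{equation}\label{eq:bulk}
\Lambda_k(N)\gg V+N\qquad(1\le k\le1+c\min(V,N)).
\end{equation}

\subsection{A lower bound for Dirichlet characters}
We write $\sum^*_\chi$ for a sum over primitive characters.

\begin{mylemma}\label{lemma:GL1}
For each $C_0\ge1$ there is $C_1\ge1$ with the following property. Let $\cA=(\cA(l,m))_{l,m\le K}$ be positive semidefinite, with norm at most $C_0$ and trace at least $K/C_0$. Let $I$ be an interval of length $U\ge1$. If $Q\ge C_1$ and $Q^2U\ge C_1K$, then
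\[
\int_I\sum_{Q\le q\le2Q}\ \sumstar_{\chi\bmod q}\ \sum_{l,m\le K}\cA(l,m)\chi(l)\overline{\chi(m)}\Big(\frac lm\Big)^{-it}dt\gg_{C_0}KQ^2U .
\]
\end{mylemma}
\begin{proof}
Fix a nonzero smooth $0\le f\le1$ supported on $[1,2]$. Let $P_0$ be a large integer and $r=P_0!$. Put $\omega(q)=f(q/Q)$ if $q\equiv1\pmod r$, and $\omega(q)=0$ otherwise. We take $Q$ large in terms of $P_0$, so that $\mathcal W=\sum_qq\omega(q)\asymp Q^2/r$. By positivity we may insert the weight $\omega(q)$.

By orthogonality of characters, the matrix with entries
\[
q\,1_{l\equiv m\ (q)}-\sumstar_{\chi\bmod q}\chi(l)\overline{\chi(m)}
\]
is positive semidefinite. There are at least $q(1-\sum_{p|q}2/p)$ primitive characters modulo $q$, so its trace is at most $3qK\sum_{p|q}1/p$. Also
\[
\sum_qq\omega(q)\sum_{p|q}\frac1p\ll Q\sum_{P_0<p\le2Q}\frac1p\Big(\frac Q{pr}+1\Big)\ll\frac{\mathcal W}{P_0}.
\]
We may therefore replace the sum over $\chi$ by $q1_{l\equiv m\,(q)}$, with an error $O(C_0KU\mathcal W/P_0)$.

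The new integrand is still nonnegative. Fix an integrable $g\le1_{[0,1]}$ with $\int g>0$ and with compactly supported Fourier transform (Selberg's minorant, see \cite{Va}). If $I=[t_0,t_0+U]$, we obtain a lower bound on replacing $1_I(t)$ by $g((t-t_0)/U)$. The terms $l=m$ then contribute $\gg KU\mathcal W/C_0$.

In the other terms write $l-m=qh$. The $t$-integral vanishes unless $\log(l/m)\ll1/U$, so we may restrict to $0<|h|\ll K/(QU)$. For each such $h$,
\[
\sum_qq\omega(q)1_{l-m=qh}=\int_0^1\Psi(h\theta)e((l-m)\theta)\,d\theta,\qquad\Psi(\theta)=\sum_qq\omega(q)e(-q\theta).
\]
By Poisson summation, $\Psi(\theta)\ll(Q^2/r)(1+Q\|r\theta\|/r)^{-2}$, where $\|\cdot\|$ is here the distance to the nearest integer. Hence $\int_0^1|\Psi(h\theta)|d\theta\ll Q$. Moreover
\[
\Big|\sum_{l,m}\cA(l,m)e((l-m)\theta)(l/m)^{-it}\Big|\le C_0K.
\]
So each $h$ contributes $O(C_0KQU)$, and together they contribute $O(C_0K^2)$. The diagonal dominates both errors if first $P_0$, and then $C_1$, is chosen large enough.
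\end{proof}

\subsection{The functional equation}
Write $\cB(N,K)=\min(TN,(VN)^{2/3}K^{-1/3})$.

\begin{myprop}\label{prop:lower}
There are absolute constants $C_2,C_3\ge1$ and $0<\eta\le1/2$ such that, if $K\ge2$ and $\cB(N,K)\ge C_2(V+N)$, then
\[
\Lambda_{\lceil\eta K\rceil}(C_3N)\gg\cB(N,K).
\]
\end{myprop}

This completes the proof of Theorem \ref{thm:main}. Indeed, given $N$ and $k$, consider the pair $(N/C_3,k/\eta)$. If it satisfies the hypothesis, then $\Lambda_k(N)\gg\cB(N,k)$. If not, then $\cB(N,k)\ll V+N$. In either case, together with \eqref{eq:bulk}, we get the lower bound in \eqref{eq:main}.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Write $\cB=\cB(N,K)$. Implied constants do not depend on $C_2$, $C_3$ or $\eta$. The hypothesis implies
\begin{equation}\label{eq:Ksmall}
K\le\min(N^2/V,\ V^2/N)\le V.
\end{equation}
We shall use two consequences of the upper bound in \eqref{eq:main}:
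\begin{equation}\label{eq:two}
\Lambda_i(X)\ll V\Big(\frac Xi\Big)^{1/3}\quad(X\ll V),\qquad\Lambda_i(X)\ll\Big(1+\frac XN\Big)\cB\Big(\frac Ki\Big)^{1/3}\quad(i\le K).
\end{equation}
Recall also that $\Lambda_i(X)=0$ for $i>X$.

\emph{A second moment.} Fix a smooth $0\le f\le1$, compactly supported in $(0,1)$ and equal to $1$ on $[\eta_0,1/2]$. For a small absolute $\eta_0$, Lemma \ref{lemma:trace} shows that the positive semidefinite matrix
\[
\cA_1(l,m)=\frac1Vf\Big(\frac lK\Big)f\Big(\frac mK\Big)\sum_{\phi_j\in\cF}\frac{\lambda_j(l)\overline{\lambda_j(m)}}{R_j}
\]
has trace $\gg K$. Its $i$-th eigenvalue is $O((K/i)^{1/3})$, by \eqref{eq:two}. Replace by zero the eigenvalues with $i\le\eta_1K$, for a small absolute $\eta_1$. The resulting matrix $\cA\le\cA_1$ satisfies the hypotheses of Lemma \ref{lemma:GL1} with an absolute $C_0$. Let $C_1$ be the corresponding constant.

Put $T'=\min(T_1,T_2)$, so that $V\asymp T'T^2$. Define $U$, $Q$ and $\cN$ by
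\[
U=\min\Big(T',\frac{NK}{C_1^3T'T}\Big),\qquad Q^3UT'T=NK,\qquad\cN=Q^2U .
\]
Then $Q\ge C_1$. Also $U\ge1$ for large $C_2$, because $NK/(T'T)\asymp KTN/V\ge C_2$. Furthermore
\begin{equation}\label{eq:cN}
\cN\asymp\min\Big(\frac{KTN}V,\frac{(NK)^{2/3}}{V^{1/3}}\Big)=\frac{K\cB}V,\qquad C_2K\ll\cN\ll\min(V,N),
\end{equation}
where the last bound follows from \eqref{eq:Ksmall}. Set
\[
P_j(\chi,t)=\sum_m\lambda_j(m)\chi(m)m^{-it}f(m/K).
\]
For large $C_2$ and any interval $I$ of length $U$, Lemma \ref{lemma:GL1} gives
\begin{equation}\label{eq:Mlower}
\mathcal M:=\int_I\sum_{Q\le q\le2Q}\ \sumstar_{\chi\bmod q}\ \sum_{\phi_j\in\cF}\frac{|P_j(\chi,t)|^2}{R_j}\,dt\gg VK\cN .
\end{equation}

\emph{Dualizing one factor.} Let $\mathfrak a\in\{0,1\}$ be the parity of $\chi$. The function $L(s,\phi_j\times\chi)$ is entire, has conductor $q^3$, and has a root number $\epsilon_\chi$ independent of $j$ \cite[\S7.1]{Go}. Its gamma factor can be written as $\prod_{a=1}^3\Gamma_\mr(s+\mathfrak a+i\tau_a+ix_{j,a})$, where $x_j\in\mr^3$ is bounded and $\tau$ depends only on $T_1,T_2$. We number the $\tau_a$ so that $\tau_2$ lies between the other two, $|\tau_1-\tau_2|=3T'$ and $|\tau_1-\tau_3|=3T$.

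Take $I=-\tau_1\pm[U,2U]$, with the sign of $\tau_2-\tau_1$. Since $U\le T'$, for $t\in I$ we have
\[
|t+\tau_a|\asymp U_a,\qquad(U_1,U_2,U_3)=(U,T',T).
\]
Put $\gamma_\chi(u)=\Gamma_\mr(\frac12+\mathfrak a+u)/\Gamma_\mr(\frac12+\mathfrak a-u)$, and let $\widetilde f$ be the Mellin transform of $f$. The functional equation gives
\begin{equation}\label{eq:FE}
P_j(\chi,t)=\frac{\epsilon_\chi}{2\pi i}\int_{(1)}\widetilde f(\tfrac12-s)K^{\frac12-s}q^{3(s-it)}\prod_a\gamma_\chi(s-it-i\tau_a-ix_{j,a})\sum_n\frac{\overline{\lambda_j(n)\chi(n)}}{n^{\frac12+s-it}}\,ds .
\end{equation}
Split the sum into ranges $X/2<n\le X$, with $X=1,2,4,\dots$. For each range use the line $\Re s=\sigma$, where $\sigma=-1/4$ if $X\le N$ and $\sigma=1$ otherwise. No poles are crossed.

To separate $j$ from $\chi$ and $t$, consider
\[
G(x)=\prod_aU_a^{ix_a}\gamma_\chi(s-it-i\tau_a-ix_a).
\]
Stirling's formula gives $\gamma_\chi(u)\ll(1+|u|)^{\Re u}$ for $-3/8\le\Re u\le9/8$. So for bounded $x$ with $|\Im x_a|\le1/8$, the function $G$ is holomorphic and $O((UT'T)^\sigma(1+|s|)^4)$. By Cauchy's formula, its derivatives at bounded real points obey the same bound. After multiplying by a fixed cutoff, Fourier inversion gives
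\[
G(x_j)=\int_{\mr^3}\widehat G(\xi)e(\xi\cdot x_j)\,d\xi,\qquad\widehat G(\xi)\ll(UT'T)^\sigma\frac{(1+|s|)^4}{(1+|\xi|)^4}.
\]
Here $\widehat G$ depends on $s,t,\chi$, but not on $j$.

In $\mathcal M$ write $|P_j|^2=\overline{P_j}P_j$ and apply \eqref{eq:FE} to the second factor. The integrals over $s$ and $\xi$ converge absolutely, and we estimate them trivially. As $Q^3UT'T=NK$, the range $X$ contributes
\begin{equation}\label{eq:piece}
\ll\Big(\frac KX\Big)^{1/2}\Big(\frac NX\Big)^\sigma\sup\sum_{m\le K}\sum_{n\le X}|H(m,n)|\,\Big|\int_I\sum_{Q\le q\le2Q}\ \sumstar_{\chi\bmod q}c(\chi,t)\overline{\chi(mn)}(mn)^{it}dt\Big|,
\end{equation}
where
\[
H(m,n)=\sum_{\phi_j\in\cF}u_jR_j^{-1}\lambda_j(m)\lambda_j(n),
\]
and the supremum is over $|u_j|=1$ and $|c(\chi,t)|\le1$.

Gallagher's hybrid large sieve \cite{Ga} states that
\[
\int_I\sum_{q\le2Q}\ \sumstar_{\chi\bmod q}\Big|\sum_{n\le X}a_n\chi(n)n^{-it}\Big|^2dt\ll(\cN+X)\|a\|^2.
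\]
By its dual form, for each $m$ the squares of the last factor in \eqref{eq:piece} sum over $n$ to $O(\cN(\cN+X))$.

The matrix $H$ is the product of two matrices with singular values $\Lambda_i(K)^{1/2}$ and $\Lambda_i(X)^{1/2}$. Von Neumann's trace inequality therefore gives
\[
\sum_{m,n}|H(m,n)|^2\le h(X)^2,\qquad\text{where }h(X)^2:=\sum_i\Lambda_i(K)\Lambda_i(X).
\]
Applying Cauchy's inequality to \eqref{eq:piece} and comparing with \eqref{eq:Mlower}, we conclude that
\begin{equation}\label{eq:key}
V\cN^{1/2}\ll\sum_{X=1,2,4,\dots}\min\Big(\Big(\frac XN\Big)^{1/4},\frac NX\Big)\Big(1+\frac\cN X\Big)^{1/2}h(X).
\end{equation}

\emph{Extracting an eigenvalue.} For $X\le\cN$, the first bound in \eqref{eq:two} gives $h(X)^2\ll V^2K^{1/3}X^{2/3}$. By \eqref{eq:cN}, these terms of \eqref{eq:key} contribute
\[
\ll V\cN^{1/2}\sum_{X\le\cN}\Big(\frac XN\Big)^{1/4}\Big(\frac KX\Big)^{1/6}\ll V\cN^{1/2}\Big(\frac K\cN\Big)^{1/6}\ll C_2^{-1/6}V\cN^{1/2}.
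\]
For every $X$, \eqref{eq:two} gives $h(X)^2\ll(1+X/N)VK\cB\asymp(1+X/N)V^2\cN$. So the terms with $X>C_3N$ contribute $O(C_3^{-1/2}V\cN^{1/2})$. Since $h$ is nondecreasing, the remaining terms contribute $O(h(C_3N))$. Fixing $C_2$ and $C_3$ large, we obtain
\[
\sum_{i\le K}\Lambda_i(K)\Lambda_i(C_3N)\gg V^2\cN\asymp VK\cB .
\]
By \eqref{eq:two}, the terms with $i<\eta K$ contribute $O(C_3\eta^{1/3}VK\cB)$, and may be discarded if $\eta$ is small. The other terms total at most $\Sigma(K)\Lambda_{\lceil\eta K\rceil}(C_3N)$. Since $\Sigma(K)\ll VK$, the proposition follows.
\end{proof}

\section{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{coro:codim}]
By the min-max principle, $d$ is the number of eigenvalues exceeding $A(V+N)$. Put $K_0=\min(N^2/V,V^2/N)\le\min(V,N)$. Then
\[
(VN)^{2/3}k^{-1/3}\asymp(V+N)(K_0/k)^{1/3},
\]
so \eqref{eq:main} gives $d\le K_0$ when $A$ is large. In the stated range of $N$, both $K_0$ and $TN/(V+N)$ tend to infinity with $B$. Hence \eqref{eq:main} gives $\Lambda_k(N)>A(V+N)$ for all $k\le c(A)K_0$, with some $c(A)>0$.
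\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:moments}]
Sum the $p$-th powers of \eqref{eq:main} over $k\ll\min(V,N)$, and use $(VN)^2\le\min(V,N)(V+N)^3$. For $p=2$ the sum is the square of the Hilbert--Schmidt norm of the matrix of \eqref{eq:form}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cubes}]
Let $\|a\|=1$, and call the inner sum $A_j$. By work of Li \cite{Li} (cf.\ \cite[Lemma 2.2]{Y2}),
\[
\sum_{m^2n\le X}|\lambda_j(m,n)|^2\ll X(VX)^\varepsilon.
\]
Hence $A_j\ll N^{1/2}(VN)^\varepsilon$, and $M(\cG)\ll V^\varepsilon g$ for any subfamily $\cG$, where $g=\sum_{\phi_j\in\cG}R_j^{-1}$. The forms with $|A_j|\le1$ contribute $O(V)$. If $\cG$ consists of those with $H<|A_j|\le2H$, then Proposition \ref{prop:upper} with $k=1$ gives
\[
H^2g\ll V+N+V^\varepsilon(VN^2g)^{1/3}.
\]
Therefore $H^3g\ll H(V+N)+V^{1/2+2\varepsilon}N$. Sum over dyadic $H\ll N^{1/2}(VN)^\varepsilon$.
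\end{proof}

\section{Proof of Theorem \ref{thm:Kl}}
\subsection{Decomposition of the Kloosterman sum}
The following formula is due to K\i ral and Nakasuji \cite[(1.2)--(1.3)]{KN}. Their conventions differ from ours, so we include a proof.

\begin{mylemma}\label{lemma:KN}
With $d_i=D_i/f$, the sum $S(1,m,n,1;D_1,D_2)$ equals
\[
\sum_{f|(D_1,D_2)}f\sum_{\substack{y\bmod f,\ (y,f)=1\\d_1\equiv yd_2\ (f)}}S\Big(n,\frac{d_2-\overline yd_1}f;d_1\Big)S\Big(m,\frac{d_1-yd_2}f;d_2\Big).
\]
\end{mylemma}
\begin{proof}
Sort the terms by $f=(B_2,D_2)$. Then $(f,C_2)=1$, and the congruence forces $f|D_1$. Write $B_2=fu$, where $u$ runs over reduced residues modulo $d_2$, and choose integers with $u\overline u+d_2v=1$.

For fixed $u$, the solutions of the congruence correspond to the integer solutions $(B_1,C_1,C_2)$ of $d_1C_2+uB_1+d_2C_1=0$, taken modulo $(D_1,0,-B_2)$ and $(0,D_1,-D_2)$. These solutions are
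\[
B_1=d_2x-d_1\overline uy,\qquad C_1=-ux-d_1vy,\qquad C_2=y\qquad(x,y\in\mz).
\]
The two translations move $(x,y)$ by $(vD_1,-uf)$ and $(-\overline uD_1,-d_2f)$, which generate $D_1\mz\times f\mz$. So $x$ runs modulo $fd_1$ and $y$ modulo $f$. The coprimality conditions become $(y,f)=(x,d_1)=1$.

Reducing $Y_1B_1+Z_1C_1\equiv1$ modulo $d_1$ gives $Y_1d_2-Z_1u\equiv\overline x\pmod{d_1}$. If $y\overline y=1+fh$, we may take $Y_2=-h\overline u$ and $Z_2=\overline y$, and then $Y_2D_1-Z_2B_1=d_1\overline u-d_2x\overline y$. The total phase is therefore
\[
\frac{n\overline x}{d_1}+\frac{x(d_2-\overline yd_1)}{fd_1}+\frac{mu}{d_2}+\frac{\overline u(d_1-yd_2)}{fd_2}.
\]
The sum over $x$ vanishes unless $f\mid d_2-\overline yd_1$, in which case it is $f$ times the first Kloosterman sum. The sum over $u$ gives the second.
\end{proof}

The formula is symmetric under $(m,D_2)\leftrightarrow(n,D_1)$, so we may assume $X_1=X$ and $X_2=Y$.

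\subsection{The upper bound}
Insert Lemma \ref{lemma:KN} into $\mathcal S$, and consider the terms with $F\le f<2F$, where $F\le Y$ is a power of two. By Cauchy's inequality they contribute at most $2F(\Sigma_1\Sigma_2)^{1/2}$, where
\[
\Sigma_1=\sum_{f,d_1,d_2,y}\Big|\sum_n\beta_nS\Big(n,\frac{d_2-\overline yd_1}f;d_1\Big)\Big|^2,
\]
and $\Sigma_2$ is the corresponding sum with $\alpha$. Here $d_1\le X/F$ and $d_2\le Y/F$.

Fix $d_1$ and an integer $r$. We count the triples $(f,d_2,y)$ with $(d_2-\overline yd_1)/f\equiv r\pmod{d_1}$. For each of them, the representative $\overline y$ can be chosen so that $fr+\overline yd_1=d_2$. The vector $(f,\overline y)\in\mz^2$ determines the triple, is \emph{primitive}, and lies in the parallelogram
\[
|f|\le2F,\qquad|fr+\overline yd_1|\le Y/F,
\]
of area $8Y/d_1$. By the fact quoted before Lemma \ref{lemma:count}, there are $O(1+Y/d_1)$ such vectors. Next,
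\[
\sum_{r\bmod d_1}\Big|\sum_n\beta_nS(n,r;d_1)\Big|^2=d_1\sum_{\substack{x\bmod d_1\\(x,d_1)=1}}\Big|\sum_n\beta_ne\Big(\frac{nx}{d_1}\Big)\Big|^2 .
\]
The additive large sieve, and the same argument for $\Sigma_2$, now give
\[
\Sigma_1\ll\Big(\frac XF+Y\Big)\Big(\frac{X^2}{F^2}+N\Big)\|\beta\|^2,\qquad\Sigma_2\ll X\Big(\frac{Y^2}{F^2}+N\Big)\|\alpha\|^2 .
\]
Consequently
\begin{align*}
\frac{|\mathcal S|}{\|\alpha\|\|\beta\|}&\ll\sum_F\big(XF^{1/2}+(XY)^{1/2}F\big)\Big(\frac{XY}{F^2}+\frac{XN^{1/2}}F+N\Big)\\
&\ll X^2Y+X^2N^{1/2}+XY^{1/2}N+X^{1/2}Y^{3/2}N+X^{3/2}(YN)^{1/2}\log2Y .
\end{align*}
The last term is $O(X^{3/2}Y^{3/4}N^{1/2})$, which is the geometric mean of the first and third. This proves \eqref{eq:Kl}.

\subsection{The lower bound}
We use only the moduli $(D_1,D_2)=(pq,p)$, with $p\le Y$ prime, $q\le X/Y$ and $p\nmid q$. Lemma \ref{lemma:KN} gives
\[
S(1,m,n,1;pq,p)=\big(p+S(m,0;p)S(n,0;p)\big)S(n,\overline p;q).
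\]
The first factor is positive, and its mean over $m\bmod p$ is $p$. For $(r,q)=1$, the mean of $S(n,r;q)^2$ over $n\bmod q$ is $\varphi(q)$.

Let $\mathcal R_q$ be the set of residues $\overline p\bmod q$ that occur, so $|\mathcal R_q|\le\min(Y,X/Y)$. Choose independent random signs $\epsilon(q,r)$ for $r\in\mathcal R_q$, and set
\[
\alpha_m=1,\qquad\beta_n=\sum_q\sum_{r\in\mathcal R_q}\epsilon(q,r)S(n,r;q),\qquad\gamma_{pq,p}=\epsilon(q,\overline p).
\]
Since $N\ge X$, the ranges of $m$ and $n$ contain complete periods, and we find
\[
\mathbb E\,\mathcal S\gg N^2\sum_{p,q}p\,\varphi(q)\gg\frac{N^2X^2}{\log Y},\qquad\mathbb E\|\beta\|^2\ll N\Big(\frac XY\Big)^2\min\Big(Y,\frac XY\Big).
\]
So some choice of signs has
\[
\frac{|\mathcal S|}{\|\alpha\|\|\beta\|}\gg\frac{NXY}{\min(Y,X/Y)^{1/2}\log Y}\asymp\frac{(XY^{1/2}+X^{1/2}Y^{3/2})N}{\log Y}.
\]
This completes the proof of Theorem \ref{thm:Kl}.

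\end{document}
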